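\documentclass{article}

\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Pro}{\mathbf{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\pf}{\medskip\noindent\textbf{Proof:} }
\newcommand{\eop}{\hfill$\square$\medskip}

\title{Linear Statistics of Non-Hermitian Matrices\\ with Rough Test Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the central limit theorem for linear statistics of independent entry random matrices for test functions in $H^{1+\delta}$, for every $\delta>0$, and show that it can fail when $\delta=0$. Earlier results for general entries required two derivatives. We also show that the number of eigenvalues in a domain with rectifiable boundary has variance at most $n^{1/2+\epsilon}$, which is the conjectured exponent. Test functions and domains may meet the spectral edge. The entries are assumed to have all moments and not to be carried by the zero set of a polynomial. For real entries, roughness is allowed only away from the real line.
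\end{abstract}

\section{Introduction}

The eigenvalues of a large matrix with independent entries fill the unit disc much more evenly than independent points would. Linear statistics measure this effect, and the subject of this paper is how rough a test function may be before the effect is lost. If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of a random matrix and $f$ is a real valued function, we write
\[
N[f]=\sum_{j=1}^n f(\lambda_j),\qquad S_n[f]=N[f]-\E N[f].
\]
Our model is the following.

\begin{definition}
An \emph{independent entry matrix} is $M=(n^{-1/2}\xi_{ab})_{1\le a,b\le n}$, where the $\xi_{ab}$ are independent copies of an \emph{atom} $\xi$ with mean zero, variance one and all moments finite. Either $\xi$ is real ($\beta=1$), or it is complex with $\E\xi^2=0$ ($\beta=2$).

The atom is \emph{nondegenerate} if no nonzero polynomial in $\xi$ (when $\beta=1$), or in $\Re\xi,\Im\xi$ (when $\beta=2$), vanishes almost surely.
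\end{definition}

Every law with an absolutely continuous component is nondegenerate, and so is every real law with infinite support. We put $\mathcal U=\C$ in the complex case and $\mathcal U=\C\setminus\R$ in the real case.

For the complex Ginibre ensemble, Rider and Vir\'ag \cite{RV} proved that $S_n[f]$ is asymptotically normal when $f$ is $C^1$ near the disc, with a variance that involves only one derivative of $f$. All results for other entries have needed more. Rider and Silverstein \cite{RS} took $f$ analytic. Kopel \cite{Ko}, building on Tao and Vu \cite{TV2}, proved a four moment theorem for smooth $f$ and so treated entries matching a Gaussian to four moments. Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES1,CES2} removed the matching condition and reached $f\in H^{2+\delta}$; they also treated mesoscopic $H^2$ functions in the bulk \cite{CES3}. The limiting variance that they found is
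\begin{align*}
V[f]={}&\frac{2}{\beta}\Big(\frac1{4\pi}\int_{|z|<1}|\nabla f_\beta|^2+\frac12\sum_{k\in\mathbf Z}|k|\,|\widehat{f_\beta}(k)|^2\Big)\\
&+\Big(\E|\xi|^4-1-\frac2\beta\Big)\Big(\frac1\pi\int_{|z|<1}f-\frac1{2\pi}\int_0^{2\pi}f(e^{i\vartheta})\,d\vartheta\Big)^2 .
\end{align*}
Here $f_2=f$, $f_1(z)=(f(z)+f(\bar z))/2$, and the Fourier coefficients are taken on the unit circle. Although $V[f]\le C\|f\|_{H^1}^2$, the proofs go through Girko's formula, which contains $\Delta f$. Our main result recovers the missing derivative. It is the counterpart of the theorem of Landon and Sosoe \cite{LS} for Wigner matrices.

\begin{theorem}\label{clt}
Let $M$ have a nondegenerate atom, let $\delta>0$, and let $f\in H^{1+\delta}(\C)$ have compact support. In the real case, assume also that $f$ is of class $H^{2+\delta}$ in a neighborhood of the real line. Then $S_n[f]$ converges in distribution to a centered normal random variable with variance $V[f]$, and $\Var S_n[f]\to V[f]$.
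\end{theorem}

The new ingredient is a variance bound which is uniform in the test function.

\begin{theorem}\label{var}
Let $M$ have a nondegenerate atom, and fix a compact set $K\subset\mathcal U$, $p>2$ and $\epsilon>0$. For all large $n$ and all $f\in W^{1,p}(\C)$ supported in $K$,
\[
\Var S_n[f]\le n^\epsilon\|\nabla f\|_{p}^2 .
\]
\end{theorem}

The method also applies to indicator functions. Cipolloni, Erd\H{o}s and Kolupaiev \cite{CEK} recently bounded the variance of the number of eigenvalues in a smooth macroscopic domain in the bulk by $n^{1-1/40+\epsilon}$ for complex entries, and by $n^{1-1/106+\epsilon}$ for real entries. They conjectured the order $n^{1/2}$, which is the true order for the Ginibre ensemble. Lachi\`eze-Rey \cite{LR} obtained the conjectured exponent for discs of radius below $n^{-3/8}$, after averaging over the center. We obtain it for individual domains on all scales.

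\begin{theorem}\label{count}
Let $M$ have a nondegenerate atom, and fix a compact set $K\subset\mathcal U$ and $L,\epsilon>0$. For all large $n$ and every domain $\Omega\subset K$ bounded by a Jordan curve of length $|\partial\Omega|\le L$,
\[
\Var\#\{j:\lambda_j\in\Omega\}\le n^\epsilon\big(1+\sqrt n\,|\partial\Omega|\big).
\]
\end{theorem}

One would like to take $\delta=0$ in Theorem \ref{clt}, at least for continuous $f$. This is impossible, since there are nondegenerate laws which are purely atomic.

\begin{theorem}\label{sharp}
If the law of $\xi$ is purely atomic, there is a continuous $f\in H^1(\C)$, compactly supported in the upper half of the open unit disc, for which $S_n[f]$ is not tight.
\end{theorem}

Here is the idea behind Theorem \ref{var}. The eigenvalues have condition numbers of order $\sqrt n$, so the Poincar\'e inequality bounds the variance only by $n\|\nabla f\|_2^2$. We show that averaging the gradient of $N[f]$ over a Gaussian perturbation of variance $t/n$ divides its squared norm by about $nt$. Integrating over $t$ then removes the factor $n$. Bounding a variance through the decay of a gradient under noise is the viewpoint of \cite{Ch}. To prove the decay we follow resolvents along characteristics, as in \cite{HL,SW,CES3}, and use the two-resolvent estimate of Cipolloni, Erd\H{o}s and Xu \cite{CEX2}. The Gaussian component is removed by matching a large number of moments, and this is the only place where nondegeneracy is needed.

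Three questions are left open. We do not treat finitely supported atoms, such as random signs, which \cite{CES1,CES2} allow for smooth $f$. For real entries we do not treat rough functions or domains that meet the real line, whereas \cite{CEK} allows such domains. Finally, we do not remove the factor $n^\epsilon$, so the central limit theorem for all $C^1$ functions does not follow.

Section 2 collects the known results that we use and reduces Theorems \ref{clt}--\ref{count} to Proposition \ref{main}, which concerns matrices with a Gaussian component. It ends with the proof of Theorem \ref{sharp}. Section 3 proves Proposition \ref{main}.

\section{Comparison and the Central Limit Theorem}

\subsection{Preliminary Reductions}

An event holds with \emph{overwhelming probability} if, for every $A$, it fails with probability at most $n^{-A}$ for large $n$. We write $X\prec X'$ if, for every $\epsilon>0$, $|X|\le n^\epsilon X'$ with overwhelming probability. We use this notation for deterministic quantities too. Constants may depend on the atom, on $K$ and on fixed exponents, but never on $n$ or $f$. We write $\varphi_r=r^{-2}\varphi(\cdot/r)$.

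For an $n\times n$ matrix $D$ let $\hat D=\left(\begin{smallmatrix}0&D\\ D^*&0\end{smallmatrix}\right)$. For $z\in\C$ and $\eta>0$ put
\[
Y=M-z,\quad W=\hat Y,\quad R=(YY^*+\eta^2)^{-1},\quad \tilde R=(Y^*Y+\eta^2)^{-1},
\]
\[
G=(W-i\eta)^{-1}=\begin{pmatrix}i\eta R&Y\tilde R\\ Y^*R&i\eta\tilde R\end{pmatrix},\qquad P=\Im G=\eta\,GG^*=\begin{pmatrix}\eta R&0\\0&\eta\tilde R\end{pmatrix}.
\]
The normalized trace is denoted by $\langle\cdot\rangle$ and the least singular value of $Y$ by $\sigma(z)$. Let $\rho_s(z,\eta)$ be the positive solution of
\begin{equation}\label{dyson}
\rho=\frac{\eta+s\rho}{(\eta+s\rho)^2+|z|^2}.
\end{equation}
Both $\eta P$ and $\eta\rho_s$ increase with $\eta$. We quote the following facts.

\begin{lemma}\label{known}
There is $c_0>0$ such that, for every independent entry matrix and every $\epsilon>0$, the following hold uniformly in $|z|,|w|\le1+c_0$ and $0<\eta,\eta'\le1$. Here $\rho=\rho_1(z,\eta)$ and $\rho'=\rho_1(w,\eta')$, and the uniformity extends to atoms obeying common moment bounds.
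\begin{enumerate}
\item[(a)] $\langle P(z,\eta)\rangle-\rho\prec(n\eta)^{-1}$ and $\max_{a,b}|G_{ab}|\prec1+(n\eta)^{-1}$.
\item[(b)] If $n\eta\rho\ge n^\epsilon$ and $n\eta'\rho'\ge n^\epsilon$, then $\langle P(z,\eta)P(w,\eta')\rangle\prec\rho\rho'|z-w|^{-2}$.
\item[(c)] If $|z|\ge1+n^{-1/2+\epsilon}$, then $\sigma(z)\ge c(|z|-1)^{3/2}$ with overwhelming probability.
\item[(d)] With overwhelming probability, $\|M\|<5/2$ and all $|\lambda_j|\le1+\epsilon$.
\item[(e)] For every $A$ there is $A'$ such that $\Pro(\sigma(z)\le n^{-A'})\le n^{-A}$ for large $n$.
\end{enumerate}
\end{lemma}

Parts (a) and (c) are the local law and rigidity of \cite{AEK,CEX1}, collected in \cite[Section 3.1]{CEX2}; the extension of (a) to small $\eta$ follows from the monotonicity of $\eta P$. Part (b) is the two-resolvent law for imaginary parts, together with the bound on its deterministic term \cite[Section 3]{CEX2}. Part (d) is standard (see \cite{AEK}), and (e) is from \cite{TV1}. A union bound over a fine net makes (a)--(c) simultaneous in the parameters, as long as $\eta,\eta'\ge n^{-2}$.

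\begin{lemma}[\cite{CES1,CES2}]\label{smooth}
If $g\in H^{2+\delta}(\C)$ has compact support, then $S_n[g]$ is asymptotically normal with variance $V[g]$, and $\Var S_n[g]=V[g]+O(n^{-c})$ for some $c>0$.
\end{lemma}

The error is automatically uniform in $g$. Consider the continuous quadratic forms $Q_n(g)=\Var S_n[g]-V[g]$ on the space of $H^3$ functions supported in a fixed disc. The closed sets $\{g:|Q_n(g)|\le jn^{-1/j}\text{ for all }n\}$ cover this space, so by Baire's theorem one of them contains a ball. The parallelogram law then gives constants $c,C>0$ with
\begin{equation}\label{unif}
|\Var S_n[g]-V[g]|\le Cn^{-c}\|g\|_{H^3}^2 .
\end{equation}

Next we need a small ball estimate. Its one-point part follows the argument of \cite{SST}, with the modification for real matrices used in \cite{BGKS}.

\begin{lemma}\label{ball}
Let $M=M_0+\sqrt t\,B$, where $M_0$ is deterministic, $B$ is a Ginibre matrix with entries of variance $1/n$, and $0<t\le1$. Both matrices are real in the real case. Let $z,w$ lie in a compact set $K\subset\mathcal U$, let $0<\eta<1/2$, and let $\mathcal G=\{\|M\|\le3\}$. For every deterministic matrix $\mathcal B\ge0$,
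\begin{align}
\E\big[1_{\mathcal G}\Tr\mathcal BR(z,\eta)\big]&\le C\frac nt\,|\log\eta|\,\Tr\mathcal B,\label{one}\\
\E\big[1_{\mathcal G}\Tr R(z,\eta)\Tr R(w,\eta)\big]&\le C\frac{n^4}{t^2}\,\frac{|\log\eta|^2}{d^2}.\label{two}
\end{align}
Here $d=|z-w|$ in the complex case, and $d=\min(|z-w|,|z-\bar w|)$ in the real case.
\end{lemma}

\pf
Fix a unit vector $x$, real in the real case. Choose a unit vector $v_z$, depending only on $(1-xx^*)M$, such that $(M-z)v_z=\alpha_zx$ for a scalar $\alpha_z$. Then
\[
\langle x,Rx\rangle^{-1}=\min_{\langle a,x\rangle=1}\big(\|Y^*a\|^2+\eta^2\|a\|^2\big)\ge|\alpha_z|^2+\eta^2 .
\]
Given $(1-xx^*)M$, the pair $(\alpha_z,\alpha_w)$ is Gaussian. To bound its density we need the vectors $v$ to be quantitatively independent.

Let $z_1,\dots,z_m$ be the list $(z)$ or $(z,w)$. In the real case add the conjugate points to the list, with $v_{\bar z}=\bar v_z$. Let $\mathbf V$ have columns $v_{z_j}$. Applying $\prod_{l\ne j}(M-z_l)$ to $\mathbf Vb$, we find that on $\mathcal G$
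\[
|b_j|\prod_{l\ne j}|z_j-z_l|\le C\|\mathbf Vb\|+C\|b\|\max_l|\alpha_{z_l}|,\qquad b\in\C^m.
\]

For the list built from $z$ alone, either $|\alpha_z|\ge c$ or all singular values of $\mathbf V$ are at least $c$. The latter event is determined by $(1-xx^*)M$, and on it $\alpha_z$ has conditional density at most $Cn/t$. Hence
\[
\E\big[1_{\mathcal G}(|\alpha_z|^2+\eta^2)^{-1}\big]\le C(n/t)|\log\eta|.
\]
Summing over an eigenbasis of $\mathcal B$, or of the real matrix $\mathcal B+\bar{\mathcal B}\ge\mathcal B$ in the real case, gives (\ref{one}).

For the list built from $z$ and $w$, suppose first that $|\alpha_z|,|\alpha_w|\le cd$. Then all singular values of $\mathbf V$ are at least $cd$, and by the previous case half of them are at least $c$. For such $\mathbf V$ the conditional density of $(\alpha_z,\alpha_w)$ is at most $C(n/t)^2d^{-2}$. If instead $|\alpha_w|>cd$, we bound $(|\alpha_w|^2+\eta^2)^{-1}$ by $Cd^{-2}$ and use the one-point bound for $z$, and symmetrically. Thus
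\[
\E\big[1_{\mathcal G}\langle x,R(z,\eta)x\rangle\langle x,R(w,\eta)x\rangle\big]\le C(n/t)^2|\log\eta|^2d^{-2}.
\]
For positive matrices $R,R'$, the average of $\langle x,Rx\rangle\langle x,R'x\rangle$ over the unit sphere is at least $cn^{-2}\Tr R\Tr R'$. This gives (\ref{two}). \eop

Call an atom \emph{Gaussian divisible} if it has the form $\xi_0+\sqrt{2T}\gamma$, where $\xi_0$ is finitely supported, $\gamma$ is an independent standard Gaussian of the same class $\beta$, and $T>0$ is small in terms of $c_0$. The heart of the paper is the next statement, whose proof occupies Section 3.

\begin{proposition}\label{main}
Let $M$ have a Gaussian divisible atom, and fix a compact set $K\subset\mathcal U$ and $\epsilon,A>0$. There is $\tilde\varphi\in C_c^\infty(\C)$ of integral one such that the following hold for all large $n$ and all $f\in C^1$ supported in $K$.
\begin{enumerate}
\item[(i)] $\Var N[f]\le n^\epsilon\|\nabla f\|_2^2+n^{-A}\|f\|_{C^1}^2$.
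\item[(ii)] $\E N[|f|]\le n^{1+\epsilon}\|f\|_1+n^{-A}\|f\|_\infty$.
\item[(iii)] If $r_0=n^{-1/2-\epsilon}$ and $g=f-f*\tilde\varphi_{r_0}$, then $\E N[g]^2\le n^{1+\epsilon}\|g\|_2^2+n^{-A}\|f\|_\infty^2$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorems \ref{clt}, \ref{var} and \ref{count}}

We first transfer the Gaussian divisible case to a general atom. The proof is a resolvent swapping argument as in \cite{TV2,Ko}, in the interpolating form of \cite{KY}. Matching many moments lets us take $\eta$ almost as small as $n^{-3/2}$, and (\ref{two}) controls the smaller scales.

\begin{lemma}\label{compare}
Let $\xi$ be nondegenerate, and fix a compact set $K\subset\mathcal U$ and a small $\epsilon>0$. There is a Gaussian divisible atom, with matrix $M'$ and statistic $N'$, such that for large $n$ and all $f\in C^2$ supported in $K$,
\[
|\E N[f]-\E N'[f]|+\big|\sqrt{\Var N[f]}-\sqrt{\Var N'[f]}\big|\le n^{-1+4\epsilon}\|\Delta f\|_2 .
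\]
\end{lemma}

\pf
Fix a large $k$. The vectors of moments of orders $1,\dots,k$ of finitely supported laws form a convex set. The moment vector of $\xi$ lies in its interior. Otherwise a separating hyperplane would give a nonzero polynomial $p\ge0$ with $\E p(\xi)\le0$, contradicting nondegeneracy. Adding $\sqrt{2T}\gamma$ acts on moments by an affine map that tends to the identity as $T\to0$. So for small $T$ there is a Gaussian divisible atom matching $\xi$ to order $k$.

By Lemma \ref{known}(d) we may multiply $f$ by a fixed cutoff and assume that $K\subset\{|z|\le1+c_0\}$. Put $\eta=n^{-3/2+\epsilon}$ and
\[
L_\eta(z)=\tfrac12\log\det(YY^*+\eta^2),\qquad \Phi(z)=\eta^2\Tr R(z,\eta),\qquad N_\eta[f]=\frac1{2\pi}\int\Delta f\,L_\eta .
\]
Girko's formula states that $N[f]=N_0[f]$.

Let $F$ be a product of at most two factors of the form $L_\eta(z)$ or $\Phi(z)$, possibly at different points. We claim that, if $k$ is large enough,
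\begin{equation}\label{swap}
|\E F(M)-\E F(M')|\le n^{-20}.
\end{equation}
Interpolate linearly between the two atom laws. The derivative of $\E F$ along the interpolation is a sum of $n^2$ terms, each of which exchanges the two laws in a single entry. By Lemma \ref{known}(a), with overwhelming probability $\max|G_{ab}|\le n^{1/2-3\epsilon/4}$. The resolvent expansion shows that this persists, up to a factor of two, when the chosen entry is given any value $x$ with $|x|\le n^{-1/2+\epsilon/4}$. For such $x$, the derivatives of $F$ of order $j$ in this entry are $O(n^{C+j(1/2-3\epsilon/4)})$, with $C$ absolute. Expand $F$ to order $k$ about $x=0$. The expectations of the polynomial part agree, and the remainder is $O(n^{C-k\epsilon/2})$. The exceptional events are harmless because $\|G\|\le1/\eta$. This proves (\ref{swap}), so the lemma holds for $N_\eta$ in place of $N$.

It remains to estimate $N_\eta-N$. Since $\log(1+u)\le\frac u{1+u}(1+\log(1+u))$, we have
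\[
0\le L_\eta(z)-L_0(z)\le C\Phi(z)\log n\qquad\text{whenever }\sigma(z)\ge n^{-A'} .
\]
Logarithmic singularities are integrable, so $\int_K\E(L_\eta-L_0)^4\le n^C$. By Lemma \ref{known}(e) and the Cauchy--Schwarz inequality, for large $A'$ the points with $\sigma(z)<n^{-A'}$ contribute at most $n^{-5}\|\Delta f\|_2$ to the $L^2(\Pro)$ norm of $N_\eta-N$.

For $M'$, the estimate (\ref{two}) and the trivial bound $\Phi\le n$ give
\[
\E\,\Phi(z)\Phi(w)\le\min\big(n^2,\;Cn^{-2+4\epsilon}d^{-2}\log^2n\big)+2n^{-20}.
\]
By (\ref{swap}) the same bound holds for $M$. The integral of the right side over $w\in K$ is at most $n^{-2+5\epsilon}$. Schur's test now gives $\E(N_\eta-N)^2\le n^{-2+6\epsilon}\|\Delta f\|_2^2$ for both matrices. \eop

Combining Lemma \ref{compare} with Proposition \ref{main}, for any nondegenerate atom and any $h\in C^2$ supported in a fixed compact subset of $\mathcal U$,
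\begin{align}
\sqrt{\Var N[h]}&\prec\|\nabla h\|_2+n^{-1}\|\Delta h\|_2+n^{-10}\|h\|_{C^1},\label{v}\\
\E N[h]&\prec n\|h\|_1+n^{-1}\|\Delta h\|_2 .\label{m}
\end{align}
Below, $\varphi\ge0$ is a smooth function of integral one supported in the unit disc.

\medskip\noindent\textbf{Proof of Theorem \ref{var}:}
Normalize $\|\nabla f\|_p=1$ and let $h=f*\varphi_{1/n}$. Then $\|\nabla h\|_2\le C$ and $\|\Delta h\|_2+\|h\|_{C^1}\le Cn$, so $\Var N[h]\prec1$ by (\ref{v}).

Divide the plane into squares $Q$ of side $1/n$, and let $a_Q$ be the oscillation of $f$ on the concentric square $3Q$. Morrey's inequality gives $a_Q\le Cn^{-1+2/p}\|\nabla f\|_{L^p(3Q)}$. Only $O(n^2)$ squares matter, so $\sum a_Q^2\le C$ by H\"older's inequality. Let $F=\sum a_Q\psi_Q$, where the $\psi_Q\ge1_Q$ are rescaled copies of a smooth bump, supported in $2Q$. Then
\[
|f-h|\le F,\qquad n\|F\|_1+\|\nabla F\|_2+n^{-1}\|\Delta F\|_2+n^{-1}\|F\|_{C^1}\le C.
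\]
By (\ref{v}) and (\ref{m}), $\Var N[f-h]\le\E N[F]^2\prec1$. \eop

\noindent\textbf{Proof of Theorem \ref{clt}:}
Assume $\delta<1$. Write $f=f^0+f^1$, where $f^0\in H^{2+\delta}$ and $f^1\in H^{1+\delta}$ has compact support in $\mathcal U$. Put $f^{(u)}=f^0+f^1*\varphi_u$. Take $u=n^{-a}$ with $0<a<c/4$, where $c$ is the exponent in (\ref{unif}). With $p=2/(1-\delta/2)$, the Sobolev embedding gives
\[
\|\nabla(f-f^{(u)})\|_p\le C\|f-f^{(u)}\|_{H^{1+\delta/2}}\le Cu^{\delta/2}.
\]
So $\Var S_n[f-f^{(u)}]\to0$ by Theorem \ref{var}. For fixed small $v$ we have $\|f^{(u)}-f^{(v)}\|_{H^3}\le Cu^{-2}$, and (\ref{unif}) gives
\[
\limsup_{n\to\infty}\Var S_n[f-f^{(v)}]\le C\|f-f^{(v)}\|_{H^1}^2 .
\]
Apply Lemma \ref{smooth} to $f^{(v)}$ and let $v\to0$. \eop

\noindent\textbf{Proof of Theorem \ref{count}:}
Put $\mathcal L=|\partial\Omega|+n^{-1/2}$. The $u$-neighborhood $\Gamma_u$ of $\partial\Omega$ has area at most $Cu\mathcal L$ for $u\le n^{-1/2}$. Let $r=n^{-3/4}$, $f=1_\Omega*\varphi_r$ and $F=1_{\Gamma_{2r}}*\varphi_r$. Then $|1_\Omega-f|\le F$, so
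\[
\Var N[1_\Omega]\le2\Var N[f]+2\Var N[F]+2(\E N[F])^2 .
\]
Let $h$ be either $f$ or $F$. It is bounded by one and locally constant outside $\Gamma_{3r}$. Also $n^{-2}\|\Delta h\|_2^2\le Cn^{1/4}\mathcal L$, which makes the error in Lemma \ref{compare} admissible.

For the Gaussian divisible matrix, write $h=h*\tilde\varphi_{r_0}+g$. The functions $\nabla(h*\tilde\varphi_{r_0})$ and $g$ are supported in $\Gamma_{Cr_0}$, and are bounded by $C/r_0$ and $C$ respectively. Parts (i) and (iii) of Proposition \ref{main} give
\[
\Var N'[h]\le Cn^\epsilon(\mathcal L/r_0+nr_0\mathcal L)\le Cn^{1/2+2\epsilon}\mathcal L .
\]
Hence $\Var N[h]\prec\sqrt n\,\mathcal L$. Finally, (\ref{m}) gives $(\E N[F])^2\prec(nr\mathcal L)^2+n^{1/4}\mathcal L\le C\sqrt n\,\mathcal L$. \eop

\subsection{Proof of Theorem \ref{sharp}}

Let $U$ be an open disc with closure in the upper half of the open unit disc. Let $\mathcal X$ be the completion of $C_c^\infty(U)$ in the norm $\|f\|_\infty+\|\nabla f\|_2$. Let $Z_n(f)$ be the difference of $N[f]$ for two independent copies of $M$.

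Suppose that $S_n[f]$ is tight for every $f\in\mathcal X$. The closed sets $\{f:\sup_n\Pro(|Z_n(f)|>j)\le0.01\}$ then cover $\mathcal X$. By Baire's theorem and linearity, there is $C$ such that
\begin{equation}\label{baire}
\Pro(|Z_n(f)|>C)\le0.02\qquad\text{for all }n\text{ and all }\|f\|_{\mathcal X}\le2 .
\end{equation}

Fix a large $n$. Since the law of $M$ is purely atomic, some finite set $\Sigma\subset U$ contains all eigenvalues in $U$ of both copies with probability at least $0.99$. By the circular law and Lemma \ref{known}(e), with probability at least $0.99$ the first copy has at least $cn$ eigenvalues in $U$ and shares none of them with the second. On both events, $Z_n(f)=\sum_{x\in\Sigma}m_xf(x)$ with integers $m_x$ satisfying $\sum m_x^2\ge cn$.

Points have zero capacity in the plane, so any choice of signs on $\Sigma$ is attained by a function with $\|f\|_{\mathcal X}\le2$. For uniformly random signs, the Paley--Zygmund inequality gives $|\sum\pm m_x|\ge\frac12\sqrt{cn}$ with probability at least $3/16$. Hence some choice of signs has $\Pro(|Z_n(f)|\ge\frac12\sqrt{cn})\ge0.1$, which contradicts (\ref{baire}). \eop

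\section{Variance Bounds for Gaussian Divisible Matrices}

\subsection{Preliminary Calculations and Background}

In this section the atom is $\xi_0+\sqrt{2T}\gamma$. We realize $M$ as the endpoint $M_1$ of the process
\[
M_s=M_{1-T}+B_s,\qquad 1-T\le s\le1 .
\]
Here $M_{1-T}$ has entries $n^{-1/2}(\xi_0+\sqrt T\gamma)$, and $B$ has independent real or complex Brownian entries with $|dB_{ab}|^2=ds/n$, started from zero. Let $\F_s$ be the filtration and $\E_s$ the conditional expectation. We always write $t=1-s$.

The matrix $M_s/\sqrt s$ is an independent entry matrix. Thus Lemma \ref{known}(a),(b) hold for $M_s$ with $\rho_s$ in place of $\rho_1$, and the bound in (c) becomes $\sigma(z)\ge c(|z|^2-s)^{3/2}$. By continuity of $B$, these hold simultaneously in $s$. In the martingale arguments below we stop when one of these bounds first fails by a factor $n^\nu$, with $\nu>0$ arbitrarily small. With overwhelming probability this never happens.

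We use one more standard fact \cite{BGM}. If $X$ is a continuous Hermitian matrix martingale of size at most $2n$, started at zero, and $\|\int(dX)^2\|\le b$, then $\sup\|X\|\prec\sqrt b$.

\medskip\noindent\emph{Eigenvectors.} The spectrum of $M$ is almost surely simple. Let $u_j,v_j$ be unit left and right eigenvectors for $\lambda_j$, and let $O_j=|\langle u_j,v_j\rangle|^{-2}$. First order perturbation theory gives, for the derivative in a direction $D$,
\begin{equation}\label{deriv}
|\partial_DN[f]|\le\sum_j|\nabla f(\lambda_j)|\,O_j^{1/2}\,|\langle u_j,Dv_j\rangle| .
\end{equation}
Since $\sigma(z)\sim|z-\lambda_j|O_j^{-1/2}$ as $z\to\lambda_j$, every continuous $\phi$ with compact support satisfies
\begin{equation}\label{area}
\sum_j\phi(\lambda_j)O_j=\lim_{\zeta\to0}\frac1{2\pi|\log\zeta|}\int\frac{\phi(z)\,d^2z}{\sigma(z)^2+\zeta^2}.
\end{equation}
The integral may be restricted to any neighborhood of the spectrum. This is a variant of the pseudospectral formula in \cite{BD,BKMS}. With (\ref{one}) and Fatou's lemma it gives
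\begin{equation}\label{crude}
\E\Big[1_{\mathcal G}\sum_{\lambda_j\in K}O_j\Big]\le Cn^2 .
\end{equation}

\noindent\emph{Annuli and characteristics.} Fix a small $\epsilon>0$ and put $\kappa_0=n^{-1/2+\epsilon}$. Let $\kappa$ run over the numbers $2^j\kappa_0\le2$ with $j\ge0$, and define
\[
\A_{\kappa_0}=\{\,|1-|z|^2|\le\kappa_0\},\qquad \A_\kappa=\{\kappa/2<1-|z|^2\le\kappa\}\quad(\kappa>\kappa_0).
\]
By Lemma \ref{known}(c),(d), these $O(\log n)$ sets contain the spectrum with overwhelming probability. We work on one of them, and put
\[
\theta=2\kappa_0^2/\kappa\le2\kappa,\qquad \ell=n\kappa\theta=2n^{2\epsilon}.
\]
For $z\in\A_\kappa$ and $1+\theta\le q\le1+2\theta$, set
\[
\rho=q^{-1}\sqrt{q-|z|^2},\qquad\eta_s=\rho\,(q-s).
\]
Substitution in (\ref{dyson}) shows that $\rho_s(z,\eta_s)=\rho$ for every $s$. Moreover
\begin{equation}\label{sizes}
\dot\eta_s=-\rho,\qquad\rho\asymp\sqrt\kappa,\qquad\eta_s\asymp\sqrt\kappa\,(t+\theta),\qquad\int_{1-T}^1\frac{ds}{n\eta_s^2}\le\frac C\ell .
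\end{equation}
Unless stated otherwise $q=1+\theta$, and $G_s,P_s$ are formed from $M_s-z$ and $\eta_s$. Lemma \ref{known}(a) gives $\langle P_s\rangle\asymp\rho$.

For $z\in\A_\kappa$ and any $\eta>0$, equation (\ref{dyson}) gives $\eta\ge\rho_s(s^2\rho_s^2-\kappa)$. Hence
\begin{equation}\label{cubic}
\rho_s(z,\eta)\le C\sqrt\kappa\qquad\text{or}\qquad\eta\ge c\,\rho_s(z,\eta)^3 .
\end{equation}
We also have, with overwhelming probability and for all $z\in\A_\kappa$,
\begin{equation}\label{gap}
\Big(1+\frac t\kappa\Big)\|P_s\|\le\frac C{\sqrt\kappa\,(t+\theta)} .
\end{equation}
For $t\le4\kappa$ this is the bound $\|P_s\|\le1/\eta_s$. For $t\ge4\kappa$ we have $|z|^2-s\ge3t/4$, so Lemma \ref{known}(c) gives $\|P_s\|\le C\eta_st^{-3}\le C\sqrt\kappa\,t^{-2}$.

Along a characteristic, It\^o's formula reads
\begin{equation}\label{ito}
dG=-G\,dW\,G+G\mathcal EG\,ds,\qquad\mathcal E=i(\langle P\rangle-\rho)+\mathcal T .
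\end{equation}
Here $\mathcal T=0$ in the complex case, and $\mathcal T=\frac1n\left(\begin{smallmatrix}0&G_{21}^{\mathsf T}\\ G_{12}^{\mathsf T}&0\end{smallmatrix}\right)$ in the real case. In both cases $\|\mathcal E\|\prec(n\eta)^{-1}$. Since $G$ is normal, the drift of $P$ lies between $\pm\|\mathcal E\|P/\eta$ in the sense of quadratic forms. Finally, the quadratic variation of $\Tr(H\,dW)$ has rate at most $Cn^{-1}\|H\|_{\HS}^2$.

\subsection{Eigenvectors Along the Flow}

The goal of this subsection is to bound $\sum_j|\langle u_j,Dv_j\rangle|^2$ when $D$ is known at time $s$. This takes three lemmas. The first bounds each term by the quantity
\[
\mathcal N_s(z)=\Big(1+\frac t\kappa\Big)\Tr\big(P_s\hat DP_s\hat D\big).
\]
It is a conditional form of the thermalization estimate of \cite{CEHS}.

\begin{lemma}\label{flow}
Fix $s$ and $z\in\A_\kappa$. Let $Q\ge0$ and $D$ be $\F_s$-measurable matrices of sizes $2n$ and $n$. With overwhelming probability,
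\[
\Tr(P_1Q)\le2\Tr(P_sQ),\qquad\Tr\big(P_1\hat DP_1\hat D\big)\le C\mathcal N_s(z).
\]
\end{lemma}

\pf
By (\ref{ito}), the process $Z=\Tr(PQ)$ has drift $\prec Z/(n\eta^2)$. Its quadratic variation has rate at most $Cn^{-1}\|GQG\|_{\HS}^2\le CZ^2/(n\eta^2)$. By (\ref{sizes}), the change in $\log Z$ is $\prec\ell^{-1/2}$. This proves the first claim.

For the second, we use also the characteristic with $q=1+2\theta$, and mark its quantities with a prime. Since $\eta\asymp\eta'$, the operators $P$ and $P'$ are comparable. It is therefore enough to bound
\[
Z=\Tr(P\hat DP'\hat D)=\eta\eta'\|G\hat DG'\|_{\HS}^2 .
\]
Let $Z_*=C_1(1+t/\kappa)Z_s$ with $C_1$ large, and stop when $Z$ reaches $Z_*$.

The terms $\Tr(dP\,\hat DP'\hat D)$ and $\Tr(P\hat D\,dP'\hat D)$ are estimated as in the first claim, and their total contribution is $\prec\ell^{-1/2}Z_*$. To compute the cross variation, note that the martingale parts of $dR$ and $d\tilde R$ are $-R(dB\,Y^*+Y\,dB^*)R$ and $-\tilde R(dB^*Y+Y^*dB)\tilde R$. The contractions of $dB$ with $dB^*$ give the drift
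\[
\frac{4\eta\eta'}n|X|^2,\qquad X=\Tr(DY^*RR').
\]
In the real case there are also contractions of $dB$ with itself. Each is bounded by $n^{-1}\|G\hat DG'\|_{\HS}^2$, so together they contribute $O(Z_*/\ell)$.

The Cauchy--Schwarz inequality in the singular basis of $Y$ gives
\begin{equation}\label{cs}
|X|^2\le CZ\,n\rho\,\eta^{-3}.
\end{equation}
This is too weak to use at all times, but $X$ is governed by a quantity that is almost conserved. Put $D_+=\left(\begin{smallmatrix}0&D\\0&0\end{smallmatrix}\right)$ and $\Theta=\Tr(GD_+)=\Tr(DY^*R)$. Then
\[
X=\frac{\Theta-\Theta'}{\eta'^2-\eta^2}.
\]
By (\ref{ito}), the quadratic variation of $\Theta$ has rate at most $CZ_*/(n\eta^2)$. The drift of $\Theta$ is at most
\[
|\langle P\rangle-\rho|\cdot2\eta|\Tr(DY^*R^2)|+n^{-1}\|G\|_{\HS}\|GD_+G\|_{\HS}\prec\Big(\frac{Z_*\rho}{n\eta^3}\Big)^{1/2},
\]
where the first trace is bounded as in (\ref{cs}). We integrate, treating the dyadic scales of $\eta$ separately. For all times $1-\tau\ge s$ before stopping, we get
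\[
|\Theta_{1-\tau}-\Theta_s|^2\prec\frac{Z_*}{n\kappa(\tau+\theta)},
\]
and likewise for $\Theta'$.

At time $1-\tau$ we have
\[
\partial_q\log\eta=\frac1{2(q-|z|^2)}+\frac{1-\tau}{q(q-1+\tau)}\asymp\frac{\kappa+\tau}{\kappa(\tau+\theta)},
\]
so that $\eta'^2-\eta^2\asymp\theta(\tau+\theta)(\kappa+\tau)$. Using (\ref{cs}) at time $s$ only,
\[
|\Theta_s-\Theta_s'|^2\le CZ_s\frac{n\theta^2(\kappa+t)^2}{\kappa(t+\theta)} .
\]
The integral of the drift $4\eta\eta'|X|^2/n$ is therefore at most
\[
C\int_0^t\frac{\kappa\,d\tau}{n\theta^2(\kappa+\tau)^2}\Big(|\Theta_s-\Theta_s'|^2+\frac{n^\epsilon Z_*}{n\kappa(\tau+\theta)}\Big)\le C\Big(1+\frac t\kappa\Big)Z_s+\frac{Cn^\epsilon\log n}{\ell^2}Z_*,
\]
with $C$ independent of $C_1$. If $C_1$ is large, $Z$ never reaches $Z_*$, with overwhelming probability. \eop

Moving $z$ by $n^{-10}$ changes $P_s$ by at most a factor of two as a quadratic form. So the second claim holds simultaneously for all $z\in\A_\kappa$, and we may take $z=\lambda_j$. Since $u_j$ and $v_j$ are null vectors of $(M-\lambda_j)^*$ and $M-\lambda_j$, with overwhelming probability
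\begin{equation}\label{eth}
|\langle u_j,Dv_j\rangle|^2\le\eta_1^2\Tr(P_1\hat DP_1\hat D)\le C\kappa\theta^2\mathcal N_s(\lambda_j)\qquad\text{for all }\lambda_j\in\A_\kappa .
\end{equation}
Take $D=I$ and $s=1-T$. Then $\mathcal N_s\le(1+T/\kappa)\|P_s\|\Tr P_s\le Cn$ by (\ref{gap}), and so
\begin{equation}\label{lower}
1\le C\ell\theta\,O_j\qquad\text{for all }\lambda_j\in\A_\kappa .
\end{equation}

The second lemma says that no vector is close to the kernel of $M_s-z$ for many values of $z$.

\begin{lemma}\label{bessel}
Let $\mathcal P_s=\int_{\A_\kappa}P_s(z)\,d^2z$. Then $\sup_s\|\mathcal P_s\|\prec\sqrt\kappa$. Consequently, uniformly in $s$ and $D$,
\begin{equation}\label{intN}
\int_{\A_\kappa}\mathcal N_s(z)\,d^2z\prec\frac{\|D\|_{\HS}^2}{t+\theta}.
\end{equation}
\end{lemma}

\pf
Let $|G|=(GG^*)^{1/2}$ and $\Gamma(z,w)=\langle|G_s(z)|\,|G_s(w)|\rangle$. We first bound this kernel for $z,w\in\A_\kappa$. By the spectral theorem,
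\[
|G_s(z)|\le C+C\sum_{j\ge0:\ 2^j\eta_s\le1/2}P(z,2^j\eta_s).
\]
Consider one term of this sum for each of $z$ and $w$, with parameters $\eta,\eta'$ and densities $\varrho,\varrho'$. By monotonicity, $n\eta\varrho$ and $n\eta'\varrho'$ are at least $c\ell$. Combining Lemma \ref{known}(b) with the trivial bounds $\langle P\rangle/\eta'$ and $\langle P'\rangle/\eta$, and then using (\ref{cubic}), we find
\[
\langle P(z,\eta)P(w,\eta')\rangle\prec\frac{\varrho\varrho'}{|z-w|^2+\varrho\eta+\varrho'\eta'}\le\frac{C\kappa}{|z-w|^2+n^{-1}}+\frac C{|z-w|}.
\]
The annulus has width $O(\kappa)$, so
\begin{equation}\label{schur}
\sup_{z\in\A_\kappa}\int_{\A_\kappa}\Gamma(z,w)\,d^2w\prec\kappa .
\end{equation}

Initially $\|\mathcal P_{1-T}\|\le C\kappa/\sqrt\kappa$. Fix $\nu>0$, and stop when $\|\mathcal P_s\|$ reaches $b=n^\nu\sqrt\kappa$. By (\ref{ito}) and (\ref{sizes}), the integrated drift of $\mathcal P$ has norm $\prec b/\ell$.

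The martingale differential of $\mathcal P$ is a combination of four terms: the matrix
\[
dm=\int_{\A_\kappa}G\,dB_+G\,d^2z,\qquad dB_+=\begin{pmatrix}0&dB\\0&0\end{pmatrix},
\]
and those obtained from it by replacing $G$ by $G^*$ or $dB_+$ by $dB_+^*$. Its square is at most a constant times the sum of the four products $dm\,dm^*$. In both symmetry classes, $dB_+H\,dB_+^*$ is $n^{-1}\Tr H_{22}\,ds$ times the projection on the first block. Since $|G|$ is block diagonal, the Cauchy--Schwarz inequality gives $n^{-1}|\Tr(G(z)G(w)^*)_{22}|\le2\Gamma(z,w)$. Hence, for a unit vector $x$, Schur's test and (\ref{schur}) yield
\[
\frac{\langle x,dm\,dm^*x\rangle}{ds}\le2\iint\Gamma(z,w)\|G(z)x\|\,\|G(w)x\|\prec\kappa\int\|G(z)x\|^2\le\frac{C\kappa b}{\sqrt\kappa\,(t+\theta)},
\]
uniformly in $x$. The other three terms obey the same bound. The total quadratic variation has norm $\prec\sqrt\kappa\,b$, so the martingale has norm $\prec n^{-\nu/2}b$. Thus the level $b$ is not reached, with overwhelming probability.

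For (\ref{intN}), bound one factor $P_s$ in $\mathcal N_s$ by (\ref{gap}). What remains integrates to $\Tr(\hat D\mathcal P_s\hat D)\le2\|\mathcal P_s\|\,\|D\|_{\HS}^2$. \eop

The third lemma converts sums over eigenvalues into integrals.

\begin{lemma}\label{wegner}
For each $s<1$ there is an event $\Xi$ of overwhelming probability such that, for every $\F_s$-measurable function $\phi\ge0$ supported in $\A_\kappa\cap K$,
\[
\E_s\Big[1_\Xi\sum_j\phi(\lambda_j)O_j\Big]\le\frac{n^{1+8\epsilon}}{\min(t,\theta)}\int\phi .
\]
\end{lemma}

\pf
By the tower property we may assume $t\le\theta$, so that $\eta_s\le2\eta_1$. For $z\in\A_\kappa$, let $\Lambda=n^{4\epsilon}\eta_1$ and define the $\F_s$-measurable matrices
\[
\mathcal B(z)=\Lambda^2(Y_sY_s^*+\Lambda^2)^{-1},\qquad Q(z)=W_s^2(W_s^2+\Lambda^2)^{-1}.
\]
Since $\eta_1\le C\kappa^{3/2}$, the estimate (\ref{cubic}) and Lemma \ref{known}(a) bound $\langle P(z,\Lambda)\rangle$ at time $s$ by $Cn^{4\epsilon/3}\sqrt\kappa$. Therefore
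\[
\Tr\mathcal B\le Cn^{22\epsilon/3},\qquad\eta_1\Tr(P_sQ)\le2\eta_1^2\Tr(W_s^2+\Lambda^2)^{-1}\le C\ell\,n^{-8\epsilon/3}=o(1).
\]
By the first claim of Lemma \ref{flow}, applied on a fine net, with overwhelming probability $\eta_1\Tr(P_1Q)\le1/4$ for all $z\in\A_\kappa$. Let $\Xi$ be the event that this bound and the bound on $\Tr\mathcal B$ hold throughout $\A_\kappa$, and that $\|M\|\le3$.

Suppose that $\Xi$ holds and that $\sigma(z)\le\eta_1$ at time one. Let $u$ be the corresponding left singular vector. Then $\langle u,(1-\mathcal B)u\rangle\le2\eta_1\Tr(P_1Q)\le1/2$. For every $\zeta>0$ it follows that
\[
\frac1{\sigma(z)^2+\zeta^2}\le2\Tr\big(\mathcal B(z)R(z,\zeta)\big).
\]
Now apply (\ref{one}) conditionally on $\F_s$, and use (\ref{area}) and Fatou's lemma. This proves the claim for continuous $\phi$ supported in the interior of $\A_\kappa$, with $K$ slightly enlarged. It is an inequality between measures, so it extends to all $\phi$. \eop

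\subsection{Variance and Density: Proof of Proposition \ref{main}(i),(ii)}

Insert (\ref{lower}) in Lemma \ref{wegner} with $s=1-T$, and sum over the annuli. This gives $\E N[|f|]\le n^{1+11\epsilon}\|f\|_1+n^{-A}\|f\|_\infty$. Since $\epsilon$ is arbitrary, (ii) is proven.

For (i), let $F=N[f]\,\psi(\|M\|)$, where $\psi$ is a smooth cutoff equal to one on $[0,5/2]$ and to zero on $[3,\infty)$. It is enough to bound $\Var F$. The function $F$ is continuous, and it is locally Lipschitz off the algebraic set of matrices with a repeated eigenvalue. Almost every line in a coordinate direction meets this set finitely often. By (\ref{deriv}) and (\ref{crude}),
\begin{equation}\label{sob}
\E\|\nabla F\|_{\HS}^2\le n^C\|f\|_{C^1}^2 ,
\end{equation}
so $F$ belongs to the Sobolev space. The entries of $\sqrt nM_{1-T}$ are Gaussian convolutions of a compactly supported law, and therefore satisfy a Poincar\'e inequality \cite{BGMZ}. Together with the Clark--Ocone formula, this gives
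\begin{equation}\label{clark}
\Var F\le\frac Cn\,\E\|\E_{1-T}\nabla F\|_{\HS}^2+\frac1n\int_{1-T}^1\E\|\E_s\nabla F\|_{\HS}^2\,ds .
\end{equation}
Fix a large $A'$. By (\ref{sob}), the times $t\le n^{-A'}$ contribute at most $n^{-A}\|f\|_{C^1}^2$. For the other times we claim that
\begin{equation}\label{decay}
\frac1n\,\E\|\E_s\nabla F\|_{\HS}^2\le\frac{n^{22\epsilon}}t\|\nabla f\|_2^2+n^{-A}\|f\|_{C^1}^2 .
\end{equation}
Substituting this into (\ref{clark}) proves (i).

To prove (\ref{decay}), choose an $\F_s$-measurable $D$ with $\|D\|_{\HS}=1$ such that $\|\E_s\nabla F\|_{\HS}=\E_s\partial_DF$. Let $\Xi$ be the event on which $\|M\|<5/2$, the spectrum lies in the annuli, and the following hold for every $\kappa$: the bounds (\ref{eth}) and (\ref{lower}), the bound (\ref{intN}) with a factor $n^\epsilon$, and the events of Lemma \ref{wegner} for the times $s$ and $1-T$. This event has overwhelming probability.

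By (\ref{deriv}) and the Cauchy--Schwarz inequality,
\[
\big|\E_s[1_\Xi\partial_DF]\big|^2\le C\log n\sum_\kappa\E_s\Big[1_\Xi\sum_{\lambda_j\in\A_\kappa}|\nabla f(\lambda_j)|^2O_j\Big]\;\E_s\Big[1_\Xi\sum_{\lambda_j\in\A_\kappa\cap K}|\langle u_j,Dv_j\rangle|^2\Big].
\]
In the second factor, (\ref{eth}) and (\ref{lower}) bound each summand by $C\kappa\ell\theta^3\mathcal N_s(\lambda_j)O_j$. The event (\ref{intN}) is $\F_s$-measurable, so Lemma \ref{wegner} shows that this factor is at most
\[
C\kappa\ell\theta^3\cdot\frac{n^{1+8\epsilon}}{\min(t,\theta)}\cdot\frac{n^\epsilon}{t+\theta}\le Cn^{13\epsilon}\,\frac\theta t .
\]
This bound is deterministic. The expectation of the first factor is at most $n^{1+8\epsilon}\theta^{-1}\|\nabla f\|_2^2$, by Lemma \ref{wegner} at time $1-T$. The product gives the main term in (\ref{decay}).

It remains to treat the complement of $\Xi$. Where $\E_s1_{\Xi^c}\le n^{-A'}$, we have $|\E_s[1_{\Xi^c}\partial_DF]|^2\le n^{-A'}\E_s\|\nabla F\|_{\HS}^2$, and (\ref{sob}) applies. The opposite event has probability smaller than any power of $n$. On it we use the bound $\|\E_s\nabla F\|_{\HS}\le C\sqrt{n/t}\,\|F\|_\infty$, which is Gaussian integration by parts. This proves (\ref{decay}). \eop

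\subsection{Short Wavelengths: Proof of Proposition \ref{main}(iii)}

Below the eigenvalue spacing, (i) is no longer sharp. There we use instead that each eigenvalue, conditionally on all the others, has a very smooth law. The underlying fact about entire functions is classical.

\begin{lemma}\label{fock}
Let $\mu$ be a probability measure on $\C$ with density $|h(\lambda)|^2e^{-a|\lambda|^2}$, where $h$ is entire. Then $|\hat\mu(\omega)|\le e^{-|\omega|^2/8a}$, and $\int(\Im\lambda)^2d\mu\ge1/(4a)$.
\end{lemma}

\pf
On the space of entire functions in $L^2(e^{-a|\lambda|^2})$, the adjoint of multiplication by $\lambda$ is $a^{-1}\partial_\lambda$. The operator $U_bh(\lambda)=h(\lambda+b)e^{-a\bar b\lambda-a|b|^2/2}$ is unitary. For polynomials $h$, and then for all $h$ by density,
\[
\int e^{a(b\bar\lambda-\bar b\lambda)}|h|^2e^{-a|\lambda|^2}d^2\lambda=e^{-a|b|^2/2}\int(U_bh)\,\bar h\,e^{-a|\lambda|^2}d^2\lambda .
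\]
The left side is $\hat\mu$ at a frequency of modulus $2a|b|$, which gives the first claim. The second follows by letting $\omega\to0$ along the imaginary axis. \eop

Choose $\tilde\varphi$ with vanishing moments of orders $1,\dots,k$. Then $\hat g$ and its first two derivatives are bounded by $C\|f\|_\infty(r_0|\omega|)^{k-2}$. If $\mu$ is as in Lemma \ref{fock} with $a\asymp n$, Parseval's identity gives
\begin{equation}\label{small}
\Big|\int g\,d\mu\Big|+\Big|\int g\,(\Im\lambda)^2d\mu\Big|\le Cn^{1-(k-2)\epsilon}\|f\|_\infty .
\end{equation}

Condition on the variables $\xi_0$, so that $M$ has density proportional to $\exp(-\frac{\beta n}{4T}\|M-M_0\|_{\HS}^2)$. We expand $N[g]^2$ as a double sum over eigenvalues. The diagonal terms are bounded by (ii), applied to $g^2$. In the real case the same is true of the terms that pair an eigenvalue with its conjugate. For the remaining terms we mark one eigenvalue $\lambda$ and use a partial Schur decomposition, as in \cite{Ed,MO}.

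In the complex case, write $M=U\left(\begin{smallmatrix}\lambda&*\\0&M^\circ\end{smallmatrix}\right)U^*$, where the unitary $U$ depends only on the eigenline of $\lambda$. The Jacobian is $|\det(M^\circ-\lambda)|^2$ times a function of the other variables. Given those variables, $\lambda$ therefore has a law of the form in Lemma \ref{fock}, with $a=n/(2T)$. The other eigenvalues are those of $M^\circ$, and do not depend on $\lambda$. By (\ref{small}),
\[
\Big|\E\sum_{i\ne j}g(\lambda_i)g(\lambda_j)\Big|\le Cn^{3-(k-2)\epsilon}\|f\|_\infty^2 .
\]

In the real case, only eigenvalues $\lambda=x+iy$ with $y\ne0$ matter. The real and imaginary parts of the eigenvector span an invariant plane, on which $M$ acts as $x+yJ$. Here $J^2=-1$, and $J$ is determined by the eigenline. Write $M=U\left(\begin{smallmatrix}x+yJ&*\\0&M^\circ\end{smallmatrix}\right)U^{\mathsf T}$ with $U$ orthogonal. The Jacobian is $y^2|\det(M^\circ-\lambda)|^2$ times a function of the other variables. The determinant comes from moving the plane, and $y^2$ comes from scaling in the three dimensional space of traceless $2\times2$ matrices.

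The Gaussian exponent is a quadratic polynomial in $(x,y)$. It therefore equals $-a|\lambda|^2$ plus the real part of a polynomial in $\lambda$, where $a=\frac n{8T}(2+\|J\|_{\HS}^2)$. If $g(\lambda)\ne0$ and $\|M\|\le3$, then $\|J\|\le C$. Up to a negligible error we may restrict to $\|J\|\le C$, a condition that does not involve $\lambda$. The conditional law of $\lambda$ is then proportional to $y^2d\mu$, with $\mu$ as in Lemma \ref{fock} and $a\asymp n$. By (\ref{small}) and the second claim of that lemma, the remaining terms contribute at most $Cn^{4-(k-2)\epsilon}\|f\|_\infty^2$.

Taking $k$ large proves (iii) in both cases. \eop

\end{document}
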